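\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uh}{\mathbf{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CP}{\operatorname{CP}}
\newcommand{\Dl}{\Delta_{\mathrm{lin}}}

\title[Kolmogorov's uniform limit theorem in free probability]{Kolmogorov's uniform limit theorem\\ for free sums and linear matrix pencils}
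\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how well a sum of $n$ free identically distributed variables can be approximated by a freely infinitely divisible one, uniformly in the distribution of the summands. This is the free counterpart of a problem of Kolmogorov. In one variable, the error in the Kolmogorov distance has exact order $1/n$, whereas the classical order is $n^{-2/3}$. For $d$-tuples of possibly unbounded operators, tested simultaneously on all selfadjoint linear matrix pencils, the exact order is $\min(1,d/n)$. The same approximating tuple serves for all noncommutative polynomials. For rare summands, which need not be identically distributed, we obtain a compound Poisson approximation whose error depends neither on $n$ nor on $d$. The proofs adapt the operator-valued Lindeberg method of Banna and Mai to summands without moments.
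\end{abstract}

\maketitle

\section{Introduction}

The convolution powers $\mu^{*n}$ of a probability measure on $\R$ need not have a nondegenerate limit under any normalization. Kolmogorov \cite{Kol} discovered in 1956 that they nevertheless approach the \emph{class} of infinitely divisible distributions, uniformly in $\mu$ and at a rate of at least $n^{-1/5}$ in the uniform distance between distribution functions. He asked for the true rate. After work of Prokhorov, Meshalkin, Le Cam and others, Arak \cite{Arak} proved that it is exactly $n^{-2/3}$. The natural approximants, the shifted accompanying compound Poisson laws, achieve only $n^{-1/3}$ \cite{LeCam,IP}. The monograph \cite{AZ} gives an account of this theory, and Presman \cite{Pre} extended the bound $n^{-1/3}$ to several dimensions.

In free probability, the qualitative theory of limits of sums runs parallel to the classical one \cite{BP,CG08,BPV}. The study of Kolmogorov's problem for the free convolution $\boxplus$ was begun by Chistyakov and G\"otze \cite{CG13a}. They showed that, for each fixed $\mu$, the Kolmogorov distance $\Delta$ from $\mu^{\boxplus n}$ to the class $\mathcal{I}^\boxplus$ of freely infinitely divisible laws tends to zero. Their bound depends on $\mu$ and is at best of order $n^{-1/2}$. Under moment assumptions, further bounds follow from the free Berry--Esseen theorem \cite{CG08,MS26} and from the expansions in \cite{CG13b}, which give the order $1/n$ with a constant depending on the normalized fourth moment. We are not aware of any bound that is uniform in $\mu$, nor of any result on this problem in several variables.

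In this paper we solve the uniform problem in every dimension. In one variable, there is a universal constant $c>0$ such that
\[
\frac{c}{n}\ \le\ \sup_{\mu}\ \inf_{\nu\in\mathcal{I}^\boxplus}\Delta(\mu^{\boxplus n},\nu)\ \le\ \frac{64}{n}
\qquad\text{for all } n\ge 1,
\]
where $\mu$ runs over all Borel probability measures on $\R$. The free rate is thus faster than the classical one. Moreover, it is attained by shifted accompanying laws.

A tuple of noncommuting variables has no distribution function. Following \cite{BM}, we evaluate test functions on it and compare the resulting measures. Let $\Dl(\ux,\uy)$ be the supremum of the Kolmogorov distances between the distributions of $P(\ux)$ and $P(\uy)$, over all selfadjoint linear matrix pencils $P$ of all sizes. Write $S_n(\ux)$ for the sum of $n$ free copies of the $d$-tuple $\ux$. Our main result, Theorem \ref{theo:main}, is
\[
c\,\min\Big(1,\frac dn\Big)\ \le\ \sup_{\ux}\ \inf_{\uy}\ \Dl\big(S_n(\ux),\uy\big)\ \le\ \frac{32(d+1)}{n},
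\]
where $\uy$ runs over the freely infinitely divisible $d$-tuples. No moments are assumed, and the distributions involved may have atoms. By linearization, one and the same $\uy$ approximates $S_n(\ux)$ at the rate $1/n$ under every selfadjoint polynomial.

We also treat summands that vanish outside a projection of trace at most $p$. In classical probability, a theorem of Zaitsev bounds the error of the compound Poisson approximation of such rare events by a constant times $p$ (see \cite{AZ}). Theorem \ref{theo:rare} gives the free bound $O(p\log(e/p))$, whatever the number of summands and of variables. For identically distributed summands it gives the optimal order $p$.

Our starting point is the operator-valued Lindeberg method of Banna and Mai \cite{BM}, which has a scalar precursor in the work of Kargin \cite{Kar}. They view a pencil as a matrix-valued variable and exchange each summand, with all its coordinates at once, for one having the same first two moments. The low order terms cancel, the remainder is bounded by an operator-valued Cauchy--Schwarz inequality, and linearization carries the result over to polynomials. We keep this plan, but three changes are needed because our summands have no moments. First, we exchange each summand for $t$ free copies of a version that is switched on with probability $1/t$, and we let $t$ grow continuously. Secondly, we follow the logarithmic potential rather than the Cauchy transform, since it controls the Kolmogorov distance without any smoothing. The first order terms cancel, and the remainder is quadratic in one matrix. Thirdly, we bound this matrix by the second moment of a renormalized resolvent, which is small for every distribution. This last step requires a centering that suits all pencils at once. We obtain it from a noncommutative version of the reweightings used in robust statistics \cite{KT} and in matrix sampling \cite{CLM}.

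Section \ref{section:preliminaries} fixes the notation and records the results that we quote. The theorems are stated in Section \ref{section:results}, and Section \ref{section:lemmas} collects the lemmas on which they rest. The upper bounds are proved in Section \ref{section:upper} and the lower bounds in Section \ref{section:lower}. Appendix \ref{section:linearization} contains the passage from pencils to polynomials.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries and notations}\label{section:preliminaries}

General references for this section are \cite{NS,MS}, and \cite{BV} for unbounded operators.

\subsection{Tuples and linear matrix pencils}

We work in tracial $W^*$-probability spaces $(\A,\varphi)$, enlarged when necessary. A \emph{$d$-tuple} $\ux=(x_1,\dots,x_d)$ consists of selfadjoint operators affiliated with $\A$. Two tuples have the same distribution if a trace preserving isomorphism of the generated von Neumann algebras carries one to the other. We call $\uy$ \emph{infinitely divisible} if, for every $k$, it has the distribution of $S_k(\uy^{(k)})$ for some tuple $\uy^{(k)}$. Subtuples and real linear combinations of the coordinates of such a tuple are again infinitely divisible.

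A \emph{pencil} is an expression
\[
P(\ux)=a_0\otimes 1+\sum_{i=1}^d a_i\otimes x_i
\]
with selfadjoint $a_0,\dots,a_d\in M_m(\C)$ and arbitrary $m\ge1$. We write $\tr$ for the normalized trace on $M_m(\C)$, $E=\id\otimes\varphi$, and $\mu_{P(\ux)}$ for the distribution of $P(\ux)$ under $\tr\otimes\varphi$. We identify $M_m(\C)$ and $\A$ with subalgebras of $M_m(\C)\otimes\A$.

\subsection{The Kolmogorov distance}

Let $\F_\mu(\lambda)=\mu((-\infty,\lambda])$, and put
\[
\Delta(\mu,\nu)=\sup_{\lambda\in\R}|\F_\mu(\lambda)-\F_\nu(\lambda)|,
\qquad
\Dl(\ux,\uy)=\sup_{P}\Delta(\mu_{P(\ux)},\mu_{P(\uy)}).
\]
For a selfadjoint operator $A$, the number $\F_{\mu_A}(\lambda)$ is the largest trace of a projection $q$ with $qAq\le\lambda q$. This min-max principle \cite[Section 3]{BV} has the following consequences.
\begin{enumerate}[(K1)]
\item If $A-B$ vanishes on a projection of trace $1-\delta$, then $\Delta(\mu_A,\mu_B)\le\delta$.
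\item If $A$ is bounded and $e$ is a projection of trace $1-\delta$, then $\mu_A$ is within distance $\delta$ of the distribution of $eAe$ in the compressed space.
\item If $A$ and $C$ are bounded and $C$ is invertible, then $\F_{\mu_{C^*AC}}(0)=\F_{\mu_A}(0)$.
\end{enumerate}
The \emph{truncation} of $\ux$ at level $K$ has the coordinates $x_i1_{[-K,K]}(x_i)$. By (K1), truncating each term of a finite sum of tuples changes the sum by an amount that tends to $0$ in $\Dl$ as $K\to\infty$.

For $z$ in the upper half-plane $\C^+$, let $G_\mu(z)=\int(z-\lambda)^{-1}\,d\mu(\lambda)$ and $F_\mu=1/G_\mu$. Integration by parts gives
\begin{equation}\label{eq:G-Delta}
|G_\mu(z)-G_\nu(z)|\le\frac{\pi\,\Delta(\mu,\nu)}{\Im z}.
\end{equation}
For compactly supported $\mu$, let $\cL_\mu(z)=\int\log(z-\lambda)\,d\mu(\lambda)$, with the principal branch. If $\lambda$ is not an atom of $\mu$, then $\Im\cL_\mu(\lambda+i\eta)\to\pi(1-\F_\mu(\lambda))$ as $\eta\downarrow0$. Hence
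\begin{equation}\label{eq:Delta-L}
\Delta(\mu,\nu)\le\frac1\pi\sup_{z\in\C^+}|\cL_\mu(z)-\cL_\nu(z)|.
\end{equation}

\subsection{Convolution powers and compound Poisson tuples}\label{subsec:powers}

Let $\ux$ be bounded and let $s\ge1$ be real. If $e$ is a projection of trace $1/s$ that is free from $\ux$, then the free cumulants of the compressed tuple $s\,e\ux e$ are $s$ times those of $\ux$ \cite[Lecture 14]{NS}. We denote this tuple by $S_s(\ux)$, which is consistent with the notation for integer $s$.

For every $s>0$ there is a bounded tuple $\CP_s(\ux)$, the \emph{compound Poisson tuple} of rate $s$, whose free cumulants are $s\,\varphi(x_{i_1}\cdots x_{i_k})$ \cite[Lectures 12 and 13]{NS}. It is infinitely divisible. A free sum of compound Poisson tuples is again compound Poisson.

The lower bounds use three facts about arbitrary probability measures $\alpha,\nu$ on $\R$ and integers $k\ge2$.
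\begin{enumerate}[(F1)]
\item If $\omega=z/k+(1-1/k)F_{\alpha^{\boxplus k}}(z)$, then $F_\alpha(\omega)=F_{\alpha^{\boxplus k}}(z)$ \cite{BB}.
\item If $\alpha^{\boxplus k}(\{0\})>0$, then $1-\alpha(\{0\})=\big(1-\alpha^{\boxplus k}(\{0\})\big)/k$ \cite{BB}.
\item If $\nu\in\mathcal{I}^\boxplus$, there are $a\in\R$ and a finite positive measure $\sigma$ such that, for all $z\in\C^+$ and with $w=F_\nu(z)$,
\[
z-w=a+\int\frac{1+\lambda w}{w-\lambda}\,d\sigma(\lambda).
\]
This is the free L\'evy--Khintchine formula \cite{BV}.
\end{enumerate}

\subsection{Operator-valued Cauchy transforms}\label{subsec:Cauchy}

Let $\bH^+$ be the set of $b\in M_m(\C)$ with $\Im b>0$, and let $Y=\sum_i a_i\otimes x_i$ with $\ux$ bounded. The Cauchy transform $G_Y(b)=E[(b-Y)^{-1}]$ is invertible on $\bH^+$, and $\Im G_Y(b)^{-1}\ge\Im b$. The $R$-transform
\[
R_Y(g)=\sum_{k\ge1}\sum_{i_1,\dots,i_k}\kappa_k(x_{i_1},\dots,x_{i_k})\,a_{i_1}g\,a_{i_2}\cdots g\,a_{i_k}
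\]
converges for small $g$ and is linear in the free cumulants of $\ux$. For $b^{-1}$ and $g$ small and invertible, it satisfies \cite{Voi,MS}
\begin{equation}\label{eq:R}
b=G_Y(b)^{-1}+R_Y(G_Y(b)),\qquad G_Y\big(g^{-1}+R_Y(g)\big)=g.
\end{equation}
If $Y$ and $Y'$ are built from free tuples, there is an analytic map $\sigma:\bH^+\to\bH^+$ with $\Im\sigma(b)\ge\Im b$ and $G_{Y+Y'}=G_Y\circ\sigma$ \cite{BMS}.

For $Z\in M_m(\C)\otimes\A$ we put $|Z|_c=\|E[Z^*Z]\|^{1/2}$. This is a norm, and
\begin{equation}\label{eq:CS}
|Z_1Z_2|_c\le\|Z_1\|\,|Z_2|_c,\qquad \|E[Z_1^*Z_2]\|\le|Z_1|_c\,|Z_2|_c.
\end{equation}

\section{Uniform approximation by infinitely divisible tuples}\label{section:results}

The quantity to be determined is
\[
\psi_d(n)=\sup_{\ux}\ \inf_{\uy}\ \Dl\big(S_n(\ux),\uy\big),
\]
where $\ux$ runs over all $d$-tuples and $\uy$ over the infinitely divisible ones.

\begin{theorem}\label{theo:main}
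There is a universal constant $c>0$ such that, for all integers $n,d\ge1$,
\[
c\,\min\Big(1,\frac dn\Big)\le\psi_d(n)\le\frac{32(d+1)}{n}.
\]
The lower bound remains true if only real linear combinations of the coordinates are used as test functions.
\end{theorem}

For $d=1$ this contains the two-sided bound for $\mu^{\boxplus n}$ stated in the introduction. The upper bound comes from the following more precise result, in which $n$ need not be an integer.

\begin{theorem}\label{theo:accompanying}
Let $\ux$ be a bounded $d$-tuple and let $n\ge32(d+1)+1$ be real. There is a vector $\mathbf c\in\R^d$ such that $\uy=n\mathbf c+\CP_n(\ux-\mathbf c)$ satisfies, for every pencil $P$ and every $z\in\C^+$,
\begin{equation}\label{eq:potential}
\big|\cL_{\mu_{P(S_n(\ux))}}(z)-\cL_{\mu_{P(\uy)}}(z)\big|\le\frac{30(d+1)}{n}.
\end{equation}
In particular, $\Dl(S_n(\ux),\uy)\le10(d+1)/n$.
\end{theorem}

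\begin{proof}[Proof of the upper bound in Theorem \ref{theo:main}]
For $n\le32(d+1)$ the bound is trivial. Otherwise, choose a truncation $\ux'$ of $\ux$ with $\Dl(S_n(\ux),S_n(\ux'))\le1/n$, and apply Theorem \ref{theo:accompanying} to $\ux'$.
\end{proof}

\begin{remark}
The real part of \eqref{eq:potential} is also informative. Let $L$ be a pencil with arbitrary complex coefficients. Apply \eqref{eq:potential} to the hermitization of $L$ and let $z=i\eta\to0$. Then the Fuglede--Kadison determinants of $L(S_n(\ux))$ and $L(\uy)$ agree up to a factor $e^{30(d+1)/n}$.
\end{remark}

\subsection{Noncommutative polynomials}

Every selfadjoint noncommutative polynomial $f$ can be written as $f=-v^*Q^{-1}v$, where $v\in\C^m$ and $Q$ is a pencil of some size $m$ that is invertible over the polynomial ring; see \cite[Appendix A]{BM}. Let $m(f)$ be the least such size.

\begin{corollary}\label{coro:polynomials}
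For every $d$-tuple $\ux$ and every $n$ there is an infinitely divisible tuple $\uy$ such that, for all selfadjoint polynomials $f$,
\[
\Delta\big(\mu_{f(S_n(\ux))},\mu_{f(\uy)}\big)\le\frac{32(d+1)(m(f)+1)}{n}.
\]
\end{corollary}

This follows from the tuple $\uy$ constructed above and Lemma \ref{lem:linearization}. The exponent of $n$ does not depend on the degree of $f$.

\subsection{Rare summands}

We call a tuple $\ux$ \emph{$p$-rare} if there is a projection $q$ with $\varphi(q)\le p$ and $x_i=qx_iq$ for all $i$. For such summands no centering is needed, and the number of variables disappears from the estimate.

\begin{theorem}\label{theo:rare}
Let $0<p\le1$, and let $\ux_1,\dots,\ux_n$ be free $p$-rare $d$-tuples. There is a compound Poisson tuple $\uy$ with
\[
\Dl(\ux_1+\dots+\ux_n,\uy)\le p\,\Big(40+3\log\frac1p\Big).
\]
If $n\ge2$ and the $\ux_j$ are identically distributed, the bound can be replaced by $36p$.
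\end{theorem}

\begin{remark}
The example in Section \ref{subsec:lower-d}, with $d=288$ and $n=\lceil144/p\rceil$, shows that the order $p$ cannot be improved, even if all infinitely divisible tuples are allowed. We do not know whether the logarithm is needed for non-identical summands. Kolmogorov's second uniform theorem also allows the summands to be small, rather than zero, outside the rare event. We do not treat that variant.
\end{remark}

\section{Useful lemmas and estimates}\label{section:lemmas}

\subsection{A weight that controls all pencils}

The first lemma discounts the tails of a tuple so that all affine expressions in it become bounded in terms of their second moments. For commuting variables, the fixed point equation in the proof is that of the scatter estimators in \cite{KT}, and the conclusion is close to the reweighting lemma in \cite{CLM}.

\begin{lemma}\label{lem:weight}
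Let $\ux$ be a bounded $d$-tuple, let $x_0=1$ and let $\beta>0$. There is $\rho\in\A$ with $0\le\rho\le1$ and $\varphi(1-\rho)\le(d+1)/\beta$ such that
\begin{equation}\label{eq:weight}
\|\rho^{1/2}L\|\le\sqrt\beta\;|\rho^{1/2}L|_c
\end{equation}
for all $m$ and all $L=\sum_{i=0}^dB_i\otimes x_i$ with $B_0,\dots,B_d\in M_m(\C)$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the row $(x_0,\dots,x_d)$. For $\rho\in\A$ put $\Gamma(\rho)=(\varphi(x_i\rho x_j))_{i,j=0}^d$. For a positive definite $M\in M_{d+1}(\C)$ put
\[
K_M=\Xi M^{-1}\Xi^*\in\A,\qquad \rho_M=(1+K_M/\beta)^{-1}.
\]
Fix $\epsilon>0$. The continuous map $M\mapsto\Gamma(\rho_M)+\epsilon$ sends the compact convex set $\{\epsilon\le M\le\Gamma(1)+\epsilon\}$ into itself. By Brouwer's theorem it has a fixed point $M$. Since $1-\rho_M=\rho_MK_M/\beta$, we have
\[
\beta\,\varphi(1-\rho_M)=\varphi(\rho_MK_M)=\Tr\big(M^{-1}\Gamma(\rho_M)\big)\le d+1.
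\]
Moreover, $\|\rho_M^{1/2}\Xi M^{-1/2}\|^2=\|\rho_MK_M\|\le\beta$. This means that
\[
\Xi^*\rho_M\Xi\le\beta M=\beta\big(\Gamma(\rho_M)+\epsilon\big)\qquad\text{in } M_{d+1}(\A).
\]
Let $\rho$ be a weak$^*$ cluster point of the $\rho_M$ as $\epsilon\to0$. Then $0\le\rho\le1$, $\varphi(1-\rho)\le(d+1)/\beta$ and $\Xi^*\rho\,\Xi\le\beta\,\Gamma(\rho)$. Multiplying the last inequality on the right by the column $(B_i)_i$, and on the left by its adjoint, gives $L^*\rho L\le\beta E[L^*\rho L]$.
\end{proof}

\subsection{Hybrid sums and their resolvents}\label{subsec:hybrid}

Fix bounded $d$-tuples $\ux_1,\dots,\ux_N$ and a real number $s>1$. For $t\ge1$, let $\ux_j^{[t]}$ be the tuple $\ux_j\oplus0$ in $\A\oplus\C$, where the trace gives the two summands the weights $1/t$ and $1-1/t$. The \emph{hybrid} $\uh_t$ is the free sum of the tuples $S_{st}(\ux_j^{[t]})$, $j=1,\dots,N$. Thus $\uh_1$ is the free sum of the $S_s(\ux_j)$. Each free cumulant of $\ux_j^{[t]}$ equals $1/t$ times the corresponding moment of $\ux_j$, up to $O(t^{-2})$. Hence $\uh_t$ converges in moments, as $t\to\infty$, to the free sum $\uh_\infty$ of the $\CP_s(\ux_j)$.

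Fix a pencil $P$. For $z\in\C^+$ put
\[
Y_j=P(\ux_j)-a_0,\qquad b=z-a_0,\qquad g=E[(z-P(\uh_t))^{-1}],\qquad F=g^{-1}.
\]
The next lemma combines \cite{BMS} with the subordination formula for convolution powers \cite{BB,ABFN}.

\begin{lemma}\label{lem:subordination}
There are analytic functions $\omega_j$ of $z\in\C^+$, with values in $\bH^+$, such that
\begin{gather}
t\,g=E[(\omega_j-Y_j)^{-1}]+(t-1)\,\omega_j^{-1},\label{eq:sub1}\\
b-F=st\sum_{j=1}^N(\omega_j-F).\label{eq:sub2}
\end{gather}
For each $T>1$ there is $K$ such that, on $\{\Im z>K\}\times[1,T]$, the functions $g$ and $\omega_j$ are smooth in $(z,t)$, and $F-z$ and $\omega_j-z$ are bounded.
\end{lemma}

\begin{proof}
Let $G_{j,t}$ and $R_{j,t}$ be the transforms of $P(\ux_j^{[t]})-a_0$. Equation \eqref{eq:sub1} says that $G_{j,t}(\omega_j)=g$. By Section \ref{subsec:Cauchy}, $g$ is the Cauchy transform of $P(S_{st}(\ux_j^{[t]}))-a_0$ at a point $\sigma_j$ that depends analytically on $z$ and satisfies $\Im F\ge\Im\sigma_j\ge\Im z$. Define
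\[
\omega_j=\frac{1}{st}\,\sigma_j+\Big(1-\frac1{st}\Big)F\in\bH^+.
\]
For large $\Im z$, the first identity in \eqref{eq:R} gives
\[
\sigma_j=F+st\,R_{j,t}(g),\qquad b=F+st\sum_jR_{j,t}(g).
\]
Hence $\omega_j=F+R_{j,t}(g)$, and \eqref{eq:sub2} follows. The second identity in \eqref{eq:R} gives \eqref{eq:sub1}. Both equations extend to $\C^+$ by analyticity.

The series $R_{j,t}$ have coefficients that are polynomials in $1/t$, and they converge uniformly on a fixed ball. The last assertion therefore follows from the implicit function theorem, applied to $g=(b-st\sum_jR_{j,t}(g))^{-1}$.
\end{proof}

We now renormalize the resolvent of the $j$-th summand. With $I_j=\Im\omega_j$, define
\begin{equation}\label{eq:UV}
U_j=1-I_j^{1/2}g\,(\omega_j-Y_j)\,I_j^{-1/2},\qquad V_j=(1-U_j)^{-1}-1.
\end{equation}
Let $U_j^0,V_j^0\in M_m(\C)$ be the same expressions with $Y_j$ replaced by $0$. Thus $U_j^0$ is similar to $1-g\omega_j$, and $U_j-U_j^0$ is a linear combination of the coordinates of $\ux_j$ with matrix coefficients.

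The following identities replace the moment assumptions of the usual Lindeberg method. They are obtained by taking imaginary parts, as in the stability theory of the matrix Dyson equation \cite{AEK}.

\begin{lemma}\label{lem:moments}
Let $\Theta_j=I_j^{-1/2}(\Im F-I_j)I_j^{-1/2}$. Then
\begin{gather}
E[V_j]+(t-1)V_j^0=0,\label{eq:first}\\
E[V_j^*V_j]+(t-1)(V_j^0)^*V_j^0=t\,\Theta_j,\label{eq:second}\\
0\le\Theta_j\le\frac1{st-1},\qquad \sum_{j=1}^N\tr\Theta_j\le\frac1{st-1}.\label{eq:budget}
\end{gather}
\end{lemma}

\begin{proof}
Let $\widehat E$ be the average that gives weight $1/t$ to $E$ and weight $1-1/t$ to evaluation at $Y_j=0$. With $W=(\omega_j-Y_j)^{-1}$, equation \eqref{eq:sub1} reads $\widehat E[W]=g$. Since $1+V_j=I_j^{1/2}WFI_j^{-1/2}$, this is \eqref{eq:first}.

The identity $\Im(A^{-1})=-(A^{-1})^*(\Im A)A^{-1}$, used twice, gives
\[
\Im F=-F^*(\Im g)F=\widehat E\big[(WF)^*I_j(WF)\big].
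\]
Hence $1+\Theta_j=\widehat E[(1+V_j)^*(1+V_j)]=1+\widehat E[V_j^*V_j]$. This is \eqref{eq:second}, and it shows that $\Theta_j\ge0$.

Put $D=\Im F$. The imaginary part of \eqref{eq:sub2} gives
\[
st\sum_j(D-I_j)=D-\Im z\le D,
\]
and every term of the sum is positive. Therefore $(st-1)(D-I_j)\le I_j$, which is the bound on $\Theta_j$. Equivalently, $I_j^{-1}\le\frac{st}{st-1}D^{-1}$. It follows that
\[
\sum_j\tr\Theta_j\le\frac{st}{st-1}\sum_j\tr\big(D^{-1}(D-I_j)\big)\le\frac1{st-1}.\qedhere
\]
\end{proof}

\subsection{An inequality for measures with a large atom}

The last lemma is a scalar form of Lemma \ref{lem:moments}. It will be used for the lower bound.

\begin{lemma}\label{lem:atom}
Let $\alpha$ be a probability measure on $\R$ with $\alpha(\{0\})\ge1-\theta$, where $0<\theta<1$. For $k\ge2$ and $z\in\C^+$, put $F=F_{\alpha^{\boxplus k}}(z)$ and $\omega=z/k+(1-1/k)F$. Then
\[
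(1-\theta)\,|F-z|^2\,\Im\omega\le k\theta\,|\omega|^2\,\Im(F-z).
\]
Equality holds if $\alpha=(1-\theta)\delta_0+\theta\delta_1$.
\end{lemma}

\begin{proof}
Let $V(\lambda)=F/(\omega-\lambda)-1$. By (F1), and as in Lemma \ref{lem:moments},
\[
\int V\,d\alpha=0,\qquad\int|V|^2\,d\alpha=\frac{\Im(F-\omega)}{\Im\omega}.
\]
Write $\alpha=(1-\theta)\delta_0+\theta\alpha'$. Then $\theta\int V\,d\alpha'=-(1-\theta)V(0)$, so that
\[
\int|V|^2\,d\alpha\ge(1-\theta)|V(0)|^2+\theta\Big|\int V\,d\alpha'\Big|^2=\frac{1-\theta}{\theta}\,|V(0)|^2.
\]
Equality holds if $\alpha'$ is a point mass. Finally, $V(0)=(F-\omega)/\omega$ and $F-\omega=(F-z)/k$.
\end{proof}

\section{Proof of the upper bounds}\label{section:upper}

\subsection{Operator-valued Lindeberg method by thinning}

We keep the notation of Section \ref{subsec:hybrid} and write $\cL_t=\cL_{\mu_{P(\uh_t)}}$ for $t\in[1,\infty]$. The next proposition takes the place of the telescoping sum in \cite{BM}. Its proof expresses the logarithmic potential through subordination functions; for scalar free convolutions, expressions of this kind are known, see for instance \cite{AJ}.

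\begin{proposition}\label{prop:Lindeberg}
Let $\lambda_{j,1},\dots,\lambda_{j,m}$ be the eigenvalues of $U_j^0$. Suppose that, for all $z\in\C^+$ and $t\ge1$, they have modulus at most $1/2$ and satisfy
\[
\frac sm\sum_{j=1}^N\sum_{l=1}^m|\lambda_{j,l}|^2\le\epsilon(t),
\]
where $\epsilon$ is continuous. Then $|\cL_\infty(z)-\cL_1(z)|\le\int_1^\infty\epsilon(t)\,dt$ for all $z\in\C^+$.
\end{proposition}

\begin{proof}
Fix $T>1$. We first work on $\{\Im z>K\}\times[1,T]$ with $K$ large. Using principal logarithms, define
\[
\Psi=s\sum_j\Big((\tr\otimes\varphi)\log(\omega_j-Y_j)+(t-1)\tr\log\omega_j\Big)+(stN-1)\tr\log g.
\]
By \eqref{eq:sub1}, its differential in $(z,t)$ is
\[
d\Psi=st\sum_j\tr(g\,d\omega_j)+(stN-1)\,d(\tr\log g)+s\sum_j(\tr\log\omega_j+\tr\log g)\,dt.
\]
Write \eqref{eq:sub2} as $st\sum_j\omega_j=b+(stN-1)F$. Differentiate this, multiply by $g$ and take the trace. Since $\tr(g\,dF)=-d(\tr\log g)$, we obtain
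\[
st\sum_j\tr(g\,d\omega_j)+(stN-1)\,d(\tr\log g)=\tr g\;dz+s\sum_j\tr(1-g\omega_j)\,dt.
\]
The matrices $\omega_j/z$ and $zg$ are close to $1$, so $\tr\log\omega_j+\tr\log g=\tr\log(g\omega_j)$. As $g\omega_j$ is similar to $1-U_j^0$, we conclude that
\begin{equation}\label{eq:replacement}
d\Psi=\tr g\;dz+r_t(z)\,dt,\qquad r_t(z)=s\sum_j\tr\big(\log(g\omega_j)+1-g\omega_j\big),
\end{equation}
and that $r_t(z)=\frac sm\sum_{j,l}\big(\log(1-\lambda_{j,l})+\lambda_{j,l}\big)$. In particular, the terms of first order in the $\lambda_{j,l}$ cancel.

The functions $\Psi$ and $\cL_t$ both have the $z$-derivative $\tr g$, and both equal $\log z+o(1)$ as $z\to i\infty$. Hence $\Psi=\cL_t$, and
\begin{equation}\label{eq:integrated}
\cL_T(z)-\cL_1(z)=\int_1^Tr_t(z)\,dt\qquad\text{for }\Im z>K.
\end{equation}
By the hypothesis on the eigenvalues, the formula for $r_t$ in \eqref{eq:replacement} defines an analytic function on all of $\C^+$. Since $|\log(1-\lambda)+\lambda|\le|\lambda|^2$ for $|\lambda|\le1/2$, it is bounded by $\epsilon(t)$. By Vitali's theorem, $r_t(z)$ is continuous in $t$ for every $z$. The identity theorem now extends \eqref{eq:integrated} to $\C^+$.

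Finally, the measures $\mu_{P(\uh_T)}$ converge in moments to the compactly supported measure $\mu_{P(\uh_\infty)}$. Therefore $\cL_T(z)\to\cL_\infty(z)$ as $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:accompanying}}

Put $\gamma=(n-1)^{-1/2}$, and let $\rho$ be given by Lemma \ref{lem:weight} with $\beta=1/(4\gamma^2)$. The assumption on $n$ gives
\begin{equation}\label{eq:rho}
\gamma\le\frac18,\qquad\varphi(1-\rho)\le4(d+1)\gamma^2\le\frac18.
\end{equation}
Define $c_i=\varphi(\rho x_i)/\varphi(\rho)$. A shift of $\ux$ changes neither the class of pencils nor the class of operators $L$ in \eqref{eq:weight}. We may therefore replace $\ux$ by $\ux-\mathbf c$ and assume that
\begin{equation}\label{eq:centering}
\varphi(\rho x_i)=0\qquad\text{for } i=1,\dots,d.
\end{equation}
We use Section \ref{subsec:hybrid} with $N=1$ and $s=n$, so that $\uh_1=S_n(\ux)$ and $\uh_\infty=\CP_n(\ux)$. We fix $P$, $z$ and $t$, and drop the index $j$. By \eqref{eq:second} and \eqref{eq:budget},
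\begin{equation}\label{eq:V-small}
|V|_c^2\le\frac{t}{nt-1}\le\gamma^2.
\end{equation}

\medskip
\noindent\textbf{Step 1: the weighted operator $\rho^{1/2}U$ is small.}
The relation $(1-U)(1+V)=1$ gives $U=V-UV$. The operator $U$ has the form required in \eqref{eq:weight}. Hence, by \eqref{eq:CS} and \eqref{eq:V-small},
\[
|\rho^{1/2}U|_c\le\gamma+\gamma\,\|\rho^{1/2}U\|\le\gamma+\tfrac12\,|\rho^{1/2}U|_c,
\]
and so $|\rho^{1/2}U|_c\le2\gamma$. By \eqref{eq:centering}, we have $E[\rho U]=\varphi(\rho)U^0$. Thus \eqref{eq:CS} and \eqref{eq:rho} yield
\begin{equation}\label{eq:apriori}
\|U^0\|\le\frac{2\gamma}{\sqrt{\varphi(\rho)}}<\frac13.
\end{equation}

\medskip
\noindent\textbf{Step 2: the centering gains one more order.}
Multiply $U=V-UV$ on the left by $\rho$, apply $E$, and use \eqref{eq:first}. This gives
\begin{equation}\label{eq:key}
\varphi(\rho)\,U^0+(t-1)V^0=-E[(1-\rho)V]-E[\rho UV].
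\end{equation}
By \eqref{eq:CS} and \eqref{eq:rho}, the first term on the right has norm at most $\varphi(1-\rho)^{1/2}\gamma\le2\sqrt{d+1}\,\gamma^2$.

For the second term, write $\rho^{1/2}U=\sum_kB_k\otimes\xi_k$, where the $\xi_k$ form an $L^2(\varphi)$-orthonormal basis of the span of $\rho^{1/2},\rho^{1/2}x_1,\dots,\rho^{1/2}x_d$. There are at most $d+1$ terms. By Step 1, $\|\sum_kB_k^*B_k\|\le4\gamma^2$, so each $B_k$ has norm at most $2\gamma$. The Gram matrix of the vectors $\rho^{1/2}\xi_k$ is bounded by the identity. Therefore
\[
|(\rho U)^*|_c^2=\|E[\rho UU^*\rho]\|\le\Big\|\sum_kB_kB_k^*\Big\|\le4(d+1)\gamma^2.
\]
By \eqref{eq:CS}, the second term also has norm at most $2\sqrt{d+1}\,\gamma^2$.

\medskip
\noindent\textbf{Step 3: conclusion.}
Let $\lambda$ be an eigenvalue of $U^0$. Since $V^0=U^0(1-U^0)^{-1}$, the number
\[
\lambda\Big(\varphi(\rho)+\frac{t-1}{1-\lambda}\Big)
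\]
is an eigenvalue of the left-hand side of \eqref{eq:key}. By \eqref{eq:rho} and \eqref{eq:apriori}, the bracket has real part at least $3t/4$. Hence
\[
|\lambda|\le\frac{16\sqrt{d+1}}{3t(n-1)}.
\]
Proposition \ref{prop:Lindeberg} applies, and since $n\ge65$ it gives
\[
|\cL_\infty(z)-\cL_1(z)|\le\frac{256}{9}\,\frac{(d+1)\,n}{(n-1)^2}\int_1^\infty\frac{dt}{t^2}\le\frac{30(d+1)}{n}.
\]
This is \eqref{eq:potential}. The bound on $\Dl$ follows from \eqref{eq:Delta-L}. \qed

\subsection{Proof of Theorem \ref{theo:rare}}

Truncation preserves $p$-rarity, and the bounds below are strictly smaller than those claimed. We may therefore assume that the tuples are bounded. We may also assume that $p\le1/2$, since the statements are trivial otherwise.

\medskip
\noindent\textbf{Step 1: the estimate along the hybrids.}
Consider Section \ref{subsec:hybrid} for $p$-rare tuples, with $s\ge1+36p$. Let $q_j$ be the projection belonging to the $j$-th tuple and put $p_j=\varphi(q_j)$. Then $(1-q_j)V_j=(1-q_j)V_j^0$, so \eqref{eq:first} becomes
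\[
(t-p_j)\,V_j^0=-E[q_jV_j].
\]
The Cauchy--Schwarz inequality gives $E[q_jV_j]^*E[q_jV_j]\le p_j\,E[V_j^*V_j]$. Since $t-p_j\ge t/2$, equation \eqref{eq:second} yields
\[
(V_j^0)^*V_j^0\le\frac{4p}{t}\,\Theta_j.
\]
By \eqref{eq:budget}, $\|V_j^0\|^2\le4p/(s-1)\le1/9$. Hence $U_j^0=(1+V_j^0)^{-1}V_j^0$ has norm at most $1/2$, and $(U_j^0)^*U_j^0\le\frac{9p}{t}\Theta_j$.

The sum of the squared moduli of the eigenvalues of a matrix is at most its squared Hilbert--Schmidt norm. By \eqref{eq:budget}, Proposition \ref{prop:Lindeberg} thus applies with $\epsilon(t)=9ps/(t(st-1))$. With \eqref{eq:Delta-L} we obtain
\begin{equation}\label{eq:rare}
\Dl(\uh_1,\uh_\infty)\le\frac{9p}{\pi}\,s\log\frac{s}{s-1}.
\end{equation}

\medskip
\noindent\textbf{Step 2: identically distributed summands.}
We may assume that $p\le1/36$. Take $N=1$ and $s=n\ge2$. Then $\uh_1$ is the sum in question, and \eqref{eq:rare} is at most $18p\log 2/\pi<4p$.

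\medskip
\noindent\textbf{Step 3: general summands.}
Take $N=n$ and $s=1+36p$, and apply Step 1 to the tuples $\ux_j/s$. By Section \ref{subsec:powers}, $\uh_1$ has the same free cumulants as the compression of $\ux_1+\dots+\ux_n$ by a free projection of trace $1/s$. By (K2),
\[
\Dl(\ux_1+\dots+\ux_n,\uh_1)\le1-1/s\le36p.
\]
Moreover, $s\log\frac s{s-1}\le1+\log\big(1+\frac1{36p}\big)\le1+\log\frac1p$. Adding \eqref{eq:rare} shows that $\uy=\uh_\infty$ is within distance $p(39+3\log\frac1p)$ of the sum. \qed

\section{Proof of the lower bounds}\label{section:lower}

We prove that $\psi_1(n)\ge c/n$ for all $n$, and that $\psi_d(n)\ge cd/n$ for $288\le d\le n$. Adding zero coordinates shows that $\psi_d(n)$ is nondecreasing in $d$. If $\min(d,n)<288$, then $\min(1,d/n)\le288/n$ and the first bound suffices. Otherwise we use the second one with $\min(d,n)$ coordinates. The lower bound in Theorem \ref{theo:main} follows. In this section, $c$ and $C$ denote positive universal constants.

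\subsection{The dependence on the number of summands}

Let $\mu$ be the $n$-th free convolution power of the uniform measure on $\{\pm n^{-1/2}\}$. Its $R$-transform is $n(\sqrt{1+4g^2/n}-1)/(2g)$. Evaluating at $g=1/(iy)$ for large $y$, and continuing analytically, gives
\[
F_\mu\Big(iy-\frac{i\,h(y)}{y}\Big)=iy\quad\text{for } y\ge3,
\qquad\text{where}\quad h(y)=\frac{2}{1+\sqrt{1-4/(ny^2)}}.
\]
The function $h$ is the generating series of the Catalan numbers at the point $1/(ny^2)$. Hence $h(3)-h(6)\ge1/(12n)$.

Put $(y_1,y_2)=(3,6)$, $(u_1,u_2)=(3,-6)$ and $z_j=i(y_j-h(y_j)/y_j)$, so that $7/3\le\Im z_j\le6$. For $w_1,w_2\in\C^+$ define the real number
\[
H(w_1,w_2)=\sum_{j,l=1}^2u_ju_l\Big(1-\frac{z_j-\overline{z_l}}{w_j-\overline{w_l}}\Big).
\]
A direct computation gives
\[
H\big(F_\mu(z_1),F_\mu(z_2)\big)=H(3i,6i)=\frac{h(6)-h(3)}{3}\le-\frac1{36n}.
\]
Now let $\nu\in\mathcal{I}^\boxplus$ and $w_j=F_\nu(z_j)$. By (F3),
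\[
H(w_1,w_2)=\int\Big|\sum_j\frac{u_j}{w_j-\lambda}\Big|^2(1+\lambda^2)\,d\sigma(\lambda)\ge0.
\]
If $\Delta(\mu,\nu)$ is smaller than a universal constant, then \eqref{eq:G-Delta} gives $|w_j-iy_j|\le C\Delta(\mu,\nu)$. The function $H$ is Lipschitz near $(3i,6i)$, uniformly in $n$. Therefore $\Delta(\mu,\nu)\ge c/n$.

\subsection{The dependence on the number of variables}\label{subsec:lower-d}

Let $288\le d\le n$, and let $x_1,\dots,x_d$ be mutually orthogonal projections, each of trace $1/(2n)$. Put
\[
p=\frac d{2n}\le\frac12,\qquad \ell=np=\frac d2\ge144.
\]
Each coordinate of $S_n(\ux)$ has an atom of mass at least $1/2$ at $0$. The sum of the coordinates has the distribution $\mu=((1-p)\delta_0+p\delta_1)^{\boxplus n}$.

Let $\uy$ be infinitely divisible, and let $\nu$ be the distribution of $y_1+\dots+y_d$. Suppose that each coordinate of $\uy$, and also their sum, is within Kolmogorov distance $\epsilon<1/4$ of its counterpart in $S_n(\ux)$. We show that $\epsilon\ge cp$. The idea is that the atoms limit the rate of $\nu$, and that this rate is too small for the variance of $\mu$. Fix $z=\ell+i\sqrt\ell$ and put, for $\Im F>\Im z$,
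\[
J(F)=\frac{|F-z|^2\,\Im F}{|F|^2\,\Im(F-z)}.
\]

\medskip
\noindent\textbf{Step 1: the value at $\mu$.}
Write $F=F_\mu(z)$ and $\omega=z/n+(1-1/n)F$. The measure $\mu$ has mean $\ell$ and variance at most $\ell$. The Nevanlinna representation of $F_\mu$ therefore gives $|F-z+\ell|\le\ell/\Im z=\sqrt\ell$. Consequently,
\begin{gather*}
\sqrt\ell\le\Im\omega\le\Im F\le|F|\le2\sqrt\ell,\qquad \ell/2\le|F-z|\le2\ell,\\
|F-\omega|\le2p,\qquad|\omega|\le3\sqrt\ell.
\end{gather*}
The equality case of Lemma \ref{lem:atom} reads
\[
(1-p)\,|F-z|^2\,\Im\omega=\ell\,|\omega|^2\,\Im(F-z).
\]
It implies that $\Im(F-z)\ge\sqrt\ell/72$. Since $|\omega|/|F|\ge1-2p/\sqrt\ell\ge1-p/6$, it also implies that
\begin{equation}\label{eq:J-mu}
J(F)=\frac{\ell}{1-p}\,\frac{|\omega|^2\,\Im F}{|F|^2\,\Im\omega}\ge\ell\,(1+p)\Big(1-\frac p3\Big)\ge\ell\Big(1+\frac p2\Big).
\end{equation}

\medskip
\noindent\textbf{Step 2: the value at $\nu$.}
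Each $y_i$ has an atom of mass at least $1/2-2\epsilon>0$ at $0$. Let $k$ be large, and let $\uy^{(k)}$ be a tuple such that $S_k(\uy^{(k)})$ has the distribution of $\uy$. By (F2), the kernel of each coordinate of $\uy^{(k)}$ has trace at least $1-(1/2+2\epsilon)/k$. The sum of these coordinates vanishes on the intersection of their kernels. Its distribution $\alpha$ thus satisfies
\[
\alpha(\{0\})\ge1-\frac{\ell(1+4\epsilon)}{k},\qquad\alpha^{\boxplus k}=\nu.
\]
Apply Lemma \ref{lem:atom} with $\theta=\ell(1+4\epsilon)/k$ and let $k\to\infty$. With $F'=F_\nu(z)$, we obtain
\begin{equation}\label{eq:J-nu}
|F'-z|^2\,\Im F'\le\ell(1+4\epsilon)\,|F'|^2\,\Im(F'-z).
\end{equation}

\medskip
\noindent\textbf{Step 3: comparison.}
We may assume that $\epsilon$ is smaller than a universal constant. By \eqref{eq:G-Delta} and the bound $|F|\le2\sqrt\ell$, we then have $|F'-F|\le8\pi\epsilon\sqrt\ell$. By Step 1, each of the four quantities in $J(F)$ is at least $\sqrt\ell/72$. Hence $J(F')$ is defined, and $J(F')\ge(1-C\epsilon)J(F)$. Combining \eqref{eq:J-mu} and \eqref{eq:J-nu} gives
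\[
(1-C\epsilon)\Big(1+\frac p2\Big)\le1+4\epsilon.
\]
Thus $\epsilon\ge cp=cd/(2n)$. This completes the proof of Theorem \ref{theo:main}. \qed

\appendix

\section{From pencils to polynomials}\label{section:linearization}

The linearization trick is used here as in \cite{BM}, except that we count spectral mass instead of estimating resolvents.

\begin{lemma}\label{lem:linearization}
For all $d$-tuples $\ux,\uy$ and every selfadjoint polynomial $f$,
\[
\Delta(\mu_{f(\ux)},\mu_{f(\uy)})\le(m(f)+1)\,\Dl(\ux,\uy).
\]
\end{lemma}

\begin{proof}
Suppose first that the tuples are bounded. Write $f=-v^*Q^{-1}v$ with $Q$ of size $m=m(f)$. For $\lambda\in\R$, consider the pencil
\[
P_\lambda=\begin{bmatrix}-\lambda&v^*\\ v&Q\end{bmatrix}
=\begin{bmatrix}1&v^*Q^{-1}\\0&1\end{bmatrix}
\begin{bmatrix}f-\lambda&0\\0&Q\end{bmatrix}
\begin{bmatrix}1&0\\Q^{-1}v&1\end{bmatrix}.
\]
By (K3),
\[
(m+1)\,\F_{\mu_{P_\lambda(\ux)}}(0)=\F_{\mu_{f(\ux)}}(\lambda)+m\,\F_{\mu_{Q(\ux)}}(0).
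\]
The operator $Q(u\ux)$ is invertible for all $u\in[0,1]$. Its negative spectral projection is therefore norm continuous in $u$ and has constant trace. So the last term above does not depend on $\ux$, and the inequality follows.In general, apply this to the truncations of $\ux$ and $\uy$ at level $K$. The difference between $f(\ux)$ and the value of $f$ at the truncation is a finite sum of products, each of which contains a factor $x_i1_{\{|x_i|>K\}}$. It thus vanishes on a projection whose trace tends to $1$ as $K\to\infty$. The same holds for $\uy$, and (K1) allows us to pass to the limit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEK} O.~H. Ajanki, L. Erd\H{o}s and T. Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{ABFN} M. Anshelevich, S.~T. Belinschi, M. F\'evrier and A. Nica, Convolution powers in the operator-valued framework, \emph{Trans. Amer. Math. Soc.} 365 (2013).

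\bibitem{Arak} T.~V. Arak, On the convergence rate in Kolmogorov's uniform limit theorem. I, II, \emph{Theory Probab. Appl.} 26 (1981).

\bibitem{AZ} T.~V. Arak and A.~Yu. Zaitsev, \emph{Uniform limit theorems for sums of independent random variables}, Proc. Steklov Inst. Math. 174, 1988.

\bibitem{AJ} O. Arizmendi and S.~G.~G. Johnston, Free probability via entropic optimal transport, preprint, 2023.

\bibitem{BM} M. Banna and T. Mai, Berry--Esseen bounds for the multivariate $\mathcal B$-free CLT and operator-valued matrices, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{BB} S.~T. Belinschi and H. Bercovici, Atoms and regularity for measures in a partially defined free convolution semigroup, \emph{Math. Z.} 248 (2004).

\bibitem{BMS} S.~T. Belinschi, T. Mai and R. Speicher, Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem, \emph{J. Reine Angew. Math.} 732 (2017).

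\bibitem{BPV} S.~T. Belinschi, M. Popa and V. Vinnikov, Infinite divisibility and a non-commutative Boolean-to-free Bercovici--Pata bijection, \emph{J. Funct. Anal.} 262 (2012).

\bibitem{BP} H. Bercovici and V. Pata, Stable laws and domains of attraction in free probability theory, with an appendix by P. Biane, \emph{Ann. of Math.} 149 (1999).

\bibitem{BV} H. Bercovici and D. Voiculescu, Free convolution of measures with unbounded support, \emph{Indiana Univ. Math. J.} 42 (1993).

\bibitem{CG08} G.~P. Chistyakov and F. G\"otze, Limit theorems in free probability theory. I, \emph{Ann. Probab.} 36 (2008).

\bibitem{CG13a} G.~P. Chistyakov and F. G\"otze, Free infinitely divisible approximations of $n$-fold free convolutions, in \emph{Prokhorov and Contemporary Probability Theory}, Springer, 2013.

\bibitem{CG13b} G.~P. Chistyakov and F. G\"otze, Asymptotic expansions in the CLT in free probability, \emph{Probab. Theory Related Fields} 157 (2013).

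\bibitem{CLM} M.~B. Cohen, Y.~T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford, Uniform sampling for matrix approximation, in \emph{Innovations in Theoretical Computer Science}, 2015.

\bibitem{IP} I.~A. Ibragimov and E.~L. Presman, On the rate of approach of the distributions of sums of independent random variables to accompanying distributions, \emph{Theory Probab. Appl.} 18 (1973).

\bibitem{Kar} V. Kargin, A proof of a non-commutative central limit theorem by the Lindeberg method, \emph{Electron. Commun. Probab.} 12 (2007).

\bibitem{KT} J.~T. Kent and D.~E. Tyler, Redescending $M$-estimates of multivariate location and scatter, \emph{Ann. Statist.} 19 (1991).

\bibitem{Kol} A.~N. Kolmogorov, Two uniform limit theorems for sums of independent random variables, \emph{Theory Probab. Appl.} 1 (1956).

\bibitem{LeCam} L. Le Cam, On the distribution of sums of independent random variables, in \emph{Bernoulli, Bayes, Laplace: Anniversary Volume}, Springer, 1965.

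\bibitem{MS26} M. Maejima and N. Sakuma, The Berry--Esseen estimate in the free central limit theorem, arXiv:2608.05866, 2026.

\bibitem{MS} J.~A. Mingo and R. Speicher, \emph{Free probability and random matrices}, Fields Institute Monographs 35, Springer, 2017.

\bibitem{NS} A. Nica and R. Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.

\bibitem{Pre} E.~L. Presman, On a multidimensional version of the Kolmogorov uniform theorem, \emph{Theory Probab. Appl.} 18 (1973).

\bibitem{Voi} D. Voiculescu, Operations on certain non-commutative operator-valued random variables, \emph{Ast\'erisque} 232 (1995).

\end{thebibliography}

\end{document}
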